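# Linear stability of optimal transport without regularity of the transport map

Claude

*Autonomous unpublished manuscript*

**Abstract.** Balakrishnan and Manole proved that an optimal plan depends in a Lipschitz way on its two marginals when the Brenier potential is smooth and strongly convex. We show that their inequality is one end of a scale of linear bounds, and that the other end needs no regularity of the map. If the reference measures have bounded, compactly supported densities, the $L^1$ error is at most a constant times the $W_\infty$ perturbation of the marginals. This also holds for twisted costs and on every closed Riemannian manifold. We find the optimal exponent for every pair of norms and deduce minimax rates for plugin estimators of possibly discontinuous maps. We also show that, for bounded densities in dimension $d\ge4$, the minimax squared $L^2$ risk is $n^{-1/d}$ up to logarithms.

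## 1. Introduction

Throughout, $\pi$ is an optimal plan between $P$ and $Q$, and $\hat\pi$ is any optimal plan between $\hat P$ and $\hat Q$. The cost is $|x-y|^2/2$ unless stated otherwise. A convex function is *$\beta$-smooth* if its gradient is $\beta$-Lipschitz.

### 1.1 Known results

Suppose that the Brenier map $T=\nabla\varphi$ from $P$ to $Q$ has a $\beta$-smooth and $\alpha$-strongly convex potential. The main theorem of Balakrishnan and Manole [1, Theorem 3], stated here on $\mathbb R^d$, is

$$\int|y-T(x)|^2d\hat\pi\le\beta^2a^2+2\beta ab+\frac\beta\alpha b^2,\qquad a=W_2(P,\hat P),\quad b=W_2(Q,\hat Q).\tag{1}$$

It extends the one-sample bound of [2]. Caja-Lopez, Delgadino and Kitagawa [3] prove linear bounds for nondegenerate Hölder densities on uniformly convex domains, where the map is again regular.

With less regularity, the best general bounds for maps and plans known to us are sublinear.

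* If $T$ is only Lipschitz, the $L^2$ error is of order $W^{1/2}$ (Gigli [4], Li–Nochetto [5]).
* If $P$ has a bounded density and the supports are compact, the $L^2$ error is of order $W_1^{1/4}$ (Mérigot [6]). In $L^1$ the exponent is $1/2$. Ford [7] allows both marginals to vary, Han and Zhu [8] treat manifolds, and Ruan [9] treats unbounded supports.
* For a fixed uniform source on a convex body, the $L^2$ error is of order $W_2^{1/3}$ (OpenAI [10]). Extensions, notably to log-concave sources, are in [11, 12, 13]. The linear bounds in this line of work concern potentials.

Letrouit [14] showed that, for general bounded source densities, the $L^2$ exponent with respect to $W_p$ cannot exceed $p/(2p+2)$. Ford [7] points out the resulting gap between $1/4$ and $1/3$ for $W_2$.

### 1.2 New stability bounds

Let $P,Q\in\mathcal P_2(\mathbb R^d)$, and let $K'$ be a closed set containing $\operatorname{supp}Q$. Let $\varphi:\mathbb R^d\to\mathbb R$ be convex and $\psi:K'\to\mathbb R$ be Borel, with

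$$\varphi(x)+\psi(y)\ge x\cdot y\quad\text{on }\mathbb R^d\times K',\qquad\text{and equality }\pi\text{-a.e.}$$

For $(X,Y)\sim\pi$ and a random vector $H$, define the nonnegative remainders

$$D_\varphi(H)=\varphi(X+H)-\varphi(X)-Y\cdot H,\qquad D_\psi(H)=\psi(Y+H)-\psi(Y)-X\cdot H.$$

For $\beta,\gamma>0$ we consider two conditions, in which $H$ may have any joint law with $(X,Y)$:

* $S_p(\beta)$: $\ \mathbb ED_\varphi(H)\le\frac\beta2\|H\|_{L^p}^2$ for all $H$.
* $S_q^*(\gamma)$: $\ \mathbb ED_\psi(H)\le\frac\gamma2\|H\|_{L^q}^2$ for all $H$ with $Y+H\in K'$.

**Theorem 1.** Let $p,q\in[2,\infty]$ and $1/p+1/p'=1$. Assume $S_p(\beta)$ and $S_q^*(\gamma)$. For $\hat P\in\mathcal P_2(\mathbb R^d)$ and $\hat Q\in\mathcal P_2(K')$, put

$$a=W_p(P,\hat P),\qquad b=W_q(Q,\hat Q),\qquad R=(\beta^2a^2+2\beta ab+\beta\gamma b^2)^{1/2}.$$

Then every Borel selection $T$ of $\partial\varphi$ satisfies

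$$\|y-T(x)\|_{L^{p'}(\hat\pi)}\le R+3\beta a.$$

If $p=2$ and $\varphi$ is $\beta$-smooth, the term $3\beta a$ can be dropped.

The hypotheses of (1) imply $S_2(\beta)$ and $S_2^*(1/\alpha)$, so Theorem 1 contains (1) with the same constants. Intermediate exponents need only Sobolev regularity (Remark 8). At $p=q=\infty$ the conditions hold automatically for bounded, compactly supported densities.

**Corollary 2.** Let $P,Q,\hat P,\hat Q$ be supported in $[0,1]^d$, and let $Q$ have density at most $M$.

(a) If $P$ also has density at most $M$, then

$$\int|y-T(x)|\,d\hat\pi\le2d^{3/2}M\,\big(4W_\infty(P,\hat P)+W_\infty(Q,\hat Q)\big).$$

Here $T$ is the Brenier map, defined everywhere as any Borel selection of $\partial\varphi$ with $\varphi$ as in (4) below.

(b) If $P$ is arbitrary and $T=\nabla\varphi$ with $\varphi$ convex and $\beta$-smooth, then, with $a=W_2(P,\hat P)$ and $b=W_\infty(Q,\hat Q)$,

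$$\int|y-T(x)|^2d\hat\pi\le(\beta a+b)^2+2d^2\beta Mb^2.$$

Moreover, $\|y-T(x)\|_{L^2(\hat\pi)}\le C_{d,\beta,M}\big(W_2(P,\hat P)+W_2(Q,\hat Q)^{2/3}\big)$.

In (a) the supports may be disconnected, $T$ may be discontinuous, and $\hat P,\hat Q$ may be discrete. For example, discretizing both measures on a mesh of size $h$ gives $L^1$ error $O(h)$.

The next result covers two settings. We write $\mathsf d$ for the distance on the ambient space $\mathcal M$.

* **(E)** $\mathcal M=\mathbb R^d$, the sets $K,K'$ are compact, and $c\in C^2(\mathbb R^d\times\mathbb R^d)$ satisfies $|y-y'|\le C|\nabla_xc(x,y)-\nabla_xc(x,y')|$ for $x\in K$ and $y,y'\in K'$.
* **(R)** $\mathcal M=K=K'$ is a closed connected smooth Riemannian manifold of dimension $d$, and $c=\mathsf d^2/2$.

The optimal map $T$ is defined on all of $K$ through a Kantorovich potential, as in Section 3.

**Theorem 3.** In setting (E) or (R), let $P\in\mathcal P(K)$ and $Q\in\mathcal P(K')$ have densities at most $M$. For all $\hat P\in\mathcal P(K)$, $\hat Q\in\mathcal P(K')$, $p\in[1,\infty]$ and $r\in[1,\infty)$,

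$$W_r^r(\hat\pi,\pi)+\int\mathsf d(y,T(x))^r\,d\hat\pi\le C\big(W_p(P,\hat P)+W_p(Q,\hat Q)\big)^{p/(p+1)}.$$

The exponent is $1$ when $p=\infty$. The constant depends only on the setting, $M$ and $r$.

No curvature, cut-locus or Ma–Trudinger–Wang condition is needed. The case $r=p=2$ gives the exponent $1/3$ with both marginals varying, without convexity or log-concavity.

Unlike [6, 7, 10], we assume that $Q$ has a bounded density. Part (c) below shows that the linear bound fails without this assumption.

**Proposition 4 (sharpness).** Let $d\ge2$ and take the quadratic cost.

(a) For every $(r,p)$, the exponent in Theorem 3 is optimal, already at one fixed pair $(P,Q)$ and with $\hat P=P$. In particular, under the hypotheses of that theorem, a linear bound of the $L^r$ norm by $W_p$ holds only for $(r,p)=(1,\infty)$.

(b) The exponent $2/3$ in Corollary 2(b) is optimal.

(c) If $Q$ has no density, the $L^1$ error can be at least a constant times $W_\infty(Q,\hat Q)^{1/2}$, even when $P$ is uniform on a box and $T$ is linear.

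### 1.3 New statistical results

We observe independent samples of size $n$ from $P$ and of size $m$ from $Q$, with $n,m\ge2$. For $s>0$ put

$$\epsilon_n=n^{-(s+1)/(2s+d)}\quad(d\ge3),\qquad\epsilon_n=\sqrt{\log n/n}\quad(d=2).$$

**Theorem 5.** Let $d\ge2$ and $M\ge1$. Consider (R), or (E) with $K,K'$ the closures of known bounded connected Lipschitz domains. Suppose that the densities of $P,Q$ are at least $1/M$ on $K,K'$ and are restrictions of functions of $C^s$ norm at most $M$. There are density estimators whose optimal map $\hat T$ satisfies, uniformly over this class,

$$\mathbb E\Big(\int\mathsf d(\hat T,T)\,dP\Big)^2\le C\epsilon_{n\wedge m}^2.$$

For $n=m$ and $M$ large enough, this rate is minimax optimal, up to the logarithm when $d=2$.

If the cost is quadratic and $T$ is the gradient of a $\beta$-smooth convex function, then also $\mathbb E\|\hat T-T\|_{L^2(P)}^2\le C\beta\epsilon_{n\wedge m}^2$.

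For comparison, [1, Theorem 4] obtains this $L^2$ rate on a smooth convex domain, with boundary conditions on the densities and both curvature bounds on $\varphi$.

**Theorem 6.** Fix $M>1$ and $r\ge1$, and let $n=m$. Put

$$\mathfrak R_r(n)=\inf_{\tilde T}\sup_{P,Q}\mathbb E\int|\tilde T-T|^rdP,$$

where $\tilde T$ ranges over all estimators and $P,Q$ over densities on $[0,1]^d$ bounded by $M$. For $d\ge2$ and large $n$,

$$\mathfrak R_r(n)\gtrsim n^{-1/d}(\log n)^{-9d},$$

even if $P$ is known. Conversely, $\mathfrak R_r(n)\lesssim n^{-1/d}$ for $d\ge5$, and $\mathfrak R_r(n)\lesssim n^{-1/4}\sqrt{\log n}$ for $d=4$.

The new part is the lower bound. The earlier lower bounds for squared $L^2$ risk known to us are $n^{-2/d}$ for Lipschitz maps [15] and $n^{-1/2}$ for semi-discrete maps [16]. The upper bound follows the approach of Cazelles, Pauwels and Portales [17] and Mérigot [6], and we include it for completeness. We do not determine $\mathfrak R_r(n)$ for $d=2,3$.

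### 1.4 Sources of the ideas

The gluing of couplings is from [1]. Lemma 7 is an integrated Alexandrov estimate of the kind proved by Carlier, Pegon and Tamanini [18] and by Carlier, Delalande and Mérigot [19].

Estimates of this type are used in [6, 7, 8, 17] to bound a duality gap from below, as in our Lemma 9. We also use them, for both potentials, to bound the gap from above. This makes the gap quadratic in the perturbation.

The first inequality of Section 5 appears in [20]. Moment matching is a classical tool for lower bounds, used for transport costs in [21].

## 2. Proofs of Theorem 1 and Corollary 2

**Proof of Theorem 1.** We may assume $a,b<\infty$. By the gluing lemma there are random vectors $X,Y,U,V,\hat Y$ such that

* $(X,Y)\sim\pi$ and $(U,\hat Y)\sim\hat\pi$;
* $(X,U)$ is optimal for $W_p(P,\hat P)$;
* $(Y,V)$ is optimal for $W_q(Q,\hat Q)$.

Put $A=U-X$ and $B=V-Y$. For any random vector $h\in L^p$,

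$$h\cdot\hat Y\le\varphi(U+h)+\psi(\hat Y)-U\cdot\hat Y.$$

All terms are integrable. Indeed, $\varphi$ and $\psi$ have affine minorants and $\varphi(X)+\psi(Y)=X\cdot Y$, so $\varphi(X)$ and $\psi(Y)$ are integrable. The two conditions then give integrability of $\varphi(U+h)$ and $\psi(V)$.

We have $\mathbb E\psi(\hat Y)=\mathbb E\psi(V)$, and $\mathbb E\,U\cdot\hat Y\ge\mathbb E\,U\cdot V$ by optimality of $\hat\pi$. Expanding gives

$$\varphi(U+h)+\psi(V)-U\cdot V=h\cdot Y+D_\varphi(A+h)+D_\psi(B)-A\cdot B.$$

Since $p,q\ge2$, it follows that

$$\mathbb E\,h\cdot(\hat Y-Y)\le\mathbb ED_\varphi(A+h)+\mathbb ED_\psi(B)+ab.\tag{2}$$

Take the supremum over $\|h\|_p\le t$:

$$t\|\hat Y-Y\|_{p'}\le\frac\beta2(a+t)^2+\frac\gamma2b^2+ab=\frac\beta2t^2+\beta at+\frac{R^2}{2\beta}.$$

Dividing by $t$ and minimizing gives $\|\hat Y-Y\|_{p'}\le R+\beta a$.

Next, $T(U)\in\partial\varphi(U)$ implies

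$$h\cdot(T(U)-Y)\le D_\varphi(A+h)-D_\varphi(A)\le D_\varphi(A+h).$$

Take the supremum over bounded $h$ pointing along $T(U)-Y$ with $\|h\|_p\le t$. This gives $t\|T(U)-Y\|_{p'}\le\frac\beta2(a+t)^2$, and hence $\|T(U)-Y\|_{p'}\le2\beta a$. The triangle inequality proves the first claim.

If $\varphi$ is $\beta$-smooth, then

$$D_\varphi(A+h)\le D_\varphi(A)+h\cdot(T(U)-Y)+\tfrac\beta2|h|^2.$$

Insert this in (2) with $h=(\hat Y-T(U))/\beta$. The result is $\|\hat Y-T(U)\|_2^2\le R^2$. ∎

For a convex function $\varphi$ that is differentiable at $x$, put

$$\omega_\varphi(x,r)=\sup_{|h|\le r}\big[\varphi(x+h)-\varphi(x)-\nabla\varphi(x)\cdot h\big].$$

**Lemma 7.** Let $\varphi:\mathbb R^d\to\mathbb R$ be convex, and let $t=\sqrt d\,r$. Then

$$\omega_\varphi(x,r)\le d^{-1/2}\sum_{i=1}^d\big[\varphi(x+t\mathbf e_i)+\varphi(x-t\mathbf e_i)-2\varphi(x)\big].\tag{3}$$

If each partial derivative of $\varphi$ ranges in an interval of length $\ell$, then

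$$\int_{[0,1]^d}\omega_\varphi(x,r)\,dx\le d^{3/2}\ell r^2.$$

*Proof.* The bracket defining $\omega_\varphi$ is convex and nonnegative in $h$, and vanishes at $0$. Any $h$ with $|h|\le r$ is a convex combination of $0$ and points $\pm t\mathbf e_i$, the latter with weights $|h_i|/t\le d^{-1/2}$. This proves (3).

On a line parallel to $\mathbf e_i$, the $i$th summand is the convolution of $(t-|\cdot|)_+$ with the measure $\partial_{ii}\varphi$, whose mass is at most $\ell$. Its integral over the line is therefore at most $\ell t^2$. Fubini's theorem finishes the proof. ∎

**Proof of Corollary 2.** (a) Take $K'=[0,1]^d$. Kantorovich duality provides optimal potentials satisfying, on all of $\mathbb R^d$,

$$\varphi(x)=\max_{y\in[0,1]^d}\{x\cdot y-\psi(y)\},\qquad\psi(y)=\max_{x\in[0,1]^d}\{x\cdot y-\varphi(x)\}.\tag{4}$$

Their partial derivatives lie in $[0,1]$. Almost surely $Y=\nabla\varphi(X)$ and $X=\nabla\psi(Y)$, so $D_\varphi(H)\le\omega_\varphi(X,\|H\|_\infty)$, and likewise for $\psi$. Lemma 7 gives $S_\infty(\kappa)$ and $S^*_\infty(\kappa)$ with $\kappa=2d^{3/2}M\ge1$. Then $R\le\kappa(a+b)$, and Theorem 1 applies.

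(b) Define

$$\psi(y)=\max_{x\in[0,1]^d}\Big\{x\cdot y-\varphi(x)+\frac{|y-T(x)|^2}{2\beta}\Big\}.$$

Since $\varphi^*$ is $1/\beta$-strongly convex, $\psi\le\varphi^*$. Hence $\psi^*\ge\varphi$ everywhere, while the definition of $\psi$ gives $\psi^*\le\varphi$ on the cube.

The function $\psi-|\cdot|^2/(2\beta)$ is a maximum of affine functions with slopes $x-T(x)/\beta$. Thus $\psi^*$ is $\beta$-smooth, and its gradient equals $T$ on the cube. We may therefore use the pair $(\psi^*,\psi)$ in Theorem 1.

The map $x\mapsto x-T(x)/\beta$ is $1$-Lipschitz, so Lemma 7 applies to $\psi-|\cdot|^2/(2\beta)$ with $\ell=\sqrt d$. This gives $S_\infty^*(1/\beta+2d^2M)$, and the first claim follows.

For the second claim, run the proof of Theorem 1 with $b=W_2(Q,\hat Q)$. Since $\psi$ is Lipschitz on the cube,

$$\mathbb ED_\psi(B)\le\mathbb E\omega_\psi(Y,t)+C\,\mathbb E\big[|B|1_{|B|>t}\big]\le C(t^2+b^2/t).$$

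Minimizing over $t$ gives $Cb^{4/3}$, which replaces $\gamma b^2/2$ when we use (2). ∎

**Remark 8 (intermediate exponents).** Suppose that $P$ has density at most $M$ and that $\Delta\varphi\le\beta_0+v$ as measures, where $\beta_0\ge0$, $0\le v\in L^k(\mathbb R^d)$ and $1<k<\infty$. Then $S_p(\beta)$ holds with

$$p=\frac{2k}{k-1},\qquad\beta=C_{d,k}\big(\beta_0+M^{1/k}\|v\|_k\big).$$

Indeed, let $v_i^*$ be the one-dimensional maximal function of $v$ in direction $\mathbf e_i$. For a.e. $x$ and all $t$, the $i$th summand in (3) is at most $t^2(\beta_0+v_i^*(x))$. Hence $D_\varphi(H)\le\sqrt d\,|H|^2\sum_i(\beta_0+v_i^*(X))$. Now apply Hölder's inequality and the maximal theorem. The same argument applies to $\psi$ when it is convex on $\mathbb R^d$.

## 3. General costs: proof of Theorem 3

In (E), modify $c$ outside a neighbourhood of $K\times K'$ so that it has compact support. Put $\exp_xu=x+u$ and $(\xi,\eta)=(\nabla_xc,\nabla_yc)$.

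In (R), choose for each $(x,y)$ a minimizing geodesic $\sigma:[0,1]\to\mathcal M$ from $x$ to $y$. Put $\xi(x,y)=-\dot\sigma(0)$ and $\eta(x,y)=\dot\sigma(1)$.

In both settings $\xi$ and $\eta$ are bounded, and

$$c(\exp_xu,\exp_yv)\le c(x,y)+\xi(x,y)\cdot u+\eta(x,y)\cdot v+C(|u|^2+|v|^2).\tag{5}$$

In (R) this is the standard semiconcavity of the squared distance. It follows by expanding the energy of a variation of $\sigma$ to second order, and it holds at the cut locus too.

Moreover, for $x,x'\in K$ and $y,y'\in K'$,

$$\mathsf d(y,y')\le C\,\mathsf d_{T\mathcal M}\big((x,\xi(x,y)),(x',\xi(x',y'))\big),\tag{6}$$

where $\mathsf d_{T\mathcal M}$ is the Sasaki distance on the tangent bundle, which is Euclidean in (E). In (E), inequality (6) follows from the twist assumption. In (R), it holds because $y=\exp_x(-\xi(x,y))$ and $\exp$ is Lipschitz on compact sets.

Call $(f,g)$ a *conjugate pair* if, on all of $\mathcal M$,

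$$f(x)=\min_{y\in K'}\{c(x,y)-g(y)\},\qquad g(y)=\min_{x\in K}\{c(x,y)-f(x)\}.$$

Such functions are uniformly Lipschitz, and optimal Kantorovich potentials can be chosen in this form. The *gap* $\Gamma(x,y)=c(x,y)-f(x)-g(y)$ is nonnegative on $\mathcal M\times K'$ and on $K\times\mathcal M$. Let $T:K\to K'$ be any Borel map with $\Gamma(x,T(x))=0$.

At points where $f$ is differentiable, set

$$w_f(x,t)=t^2+\sup_{|u|\le t}|f(\exp_xu)-f(x)-\nabla f(x)\cdot u|.$$

We claim that for all $t>0$,

$$w_f(x,t)\le C(t+t^2),\qquad\int_Kw_f(x,t)\,dx\le Ct^2.\tag{7}$$

The first bound is clear, and it gives the second for $t$ bounded below.

For small $t$, cover $K$ by finitely many coordinate cubes, each compactly contained in a larger one. In coordinates, $\exp_xu=x+u+O(|u|^2)$. By (5), the function $C|x|^2-f(x)$ has an affine supporting function of bounded slope at every point of the larger cube. It therefore extends to a Lipschitz convex function on $\mathbb R^d$, and Lemma 7 gives (7). The same bounds hold for $g$ on $K'$.

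**Lemma 9.** Let $(f,g)$ be a conjugate pair, let $f$ be differentiable at $x\in K$, and let $t\ge0$.

(i) For $y\in K'$,
$$t\,|\xi(x,y)-\nabla f(x)|\le\Gamma(x,y)+Cw_f(x,t).$$
In particular, $\xi(x,y)=\nabla f(x)$ if $\Gamma(x,y)=0$. The symmetric statement holds for $\eta$ and $g$.

(ii) For $x'\in K$ and $y'\in K'$,
$$t\,\mathsf d(y',T(x))\le C\big[\Gamma(x',y')+w_f(x,t+\mathsf d(x,x'))\big].$$

*Proof.* By (5) and the inequality $\Gamma(\exp_{x'}u,y')\ge0$,

$$f(\exp_{x'}u)-f(x')\le\Gamma(x',y')+\xi(x',y')\cdot u+C|u|^2.\tag{8}$$

For (i), take $(x',y')=(x,y)$ and maximize over $|u|\le t$. The particular case follows because $w_f(x,t)=o(t)$ as $t\to0$.

For (ii), let $t'=t+\mathsf d(x,x')$, and fix $r_0>0$ below the injectivity radius. If $t'\ge r_0$, the claim follows from $w_f(x,t')\ge r_0t$.

Otherwise consider $\lambda(z)=\nabla f(x)\cdot\exp_x^{-1}z$ on $B(x,r_0)$. Its first two derivatives are uniformly bounded, and $|f-f(x)-\lambda|\le w_f(x,t')$ on $\bar B(x,t')$. So, for $|u|\le t$, the left side of (8) is at least $\nabla\lambda(x')\cdot u-Cw_f(x,t')$. Therefore

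$$t\,|\nabla\lambda(x')-\xi(x',y')|\le\Gamma(x',y')+Cw_f(x,t').$$

The point $(x',\nabla\lambda(x'))$ lies within $C\mathsf d(x,x')$ of $(x,\nabla\lambda(x))=(x,\xi(x,T(x)))$. Now use (6) and $t\,\mathsf d(x,x')\le w_f(x,t')$. ∎

**Proof of Theorem 3.** Let $(f,g)$ be an optimal conjugate pair for $(P,Q)$. Construct $X,Y,U,V,\hat Y$ as in Section 2, using $W_p$ for both marginals. By Lemma 9(i) and (6), almost surely

$$Y=T(X),\qquad\xi(X,Y)=\nabla f(X),\qquad\eta(X,Y)=\nabla g(Y).$$

Put $A=\mathsf d(X,U)$, $B=\mathsf d(Y,V)$ and $\delta=W_p(P,\hat P)+W_p(Q,\hat Q)$. Fix $t>\delta^{p/(p+1)}$.

For finite $p$ we have $\mathbb E[A1_{A>t}]\le\delta^pt^{1-p}\le t^2$, and for $p=\infty$ this expectation is zero. Since $A$ is bounded and $P$ has bounded density, (7) gives

$$\mathbb Ew_f(X,t+A)\le\mathbb Ew_f(X,2t)+C\,\mathbb E[A1_{A>t}]\le Ct^2.$$

Similarly, $\mathbb Ew_g(Y,t+B)\le Ct^2$.

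Apply (5) at $(X,Y)$. The first-order terms of $c$ cancel those of $f$ and $g$, so

$$\Gamma(U,V)\le C\,[w_f(X,A)+w_g(Y,B)].$$

The pair $(U,V)$ couples $\hat P$ and $\hat Q$. By optimality of $\hat\pi$,

$$\mathbb E\,\Gamma(U,\hat Y)\le\mathbb E\,\Gamma(U,V)\le Ct^2.$$

Apply Lemma 9(ii) with $x=X$, first to $(x',y')=(U,\hat Y)$ and then to $(U,T(U))$. This gives

$$\mathbb E\,\mathsf d(\hat Y,Y)+\mathbb E\,\mathsf d(T(U),Y)\le Ct.$$

Also $\mathbb EA\le\delta\le Ct$. Letting $t\downarrow\delta^{p/(p+1)}$ proves the case $r=1$. All distances are bounded, so the case $r>1$ follows. ∎

## 4. Proof of Proposition 4

We work in the plane. For $d>2$, take products with the uniform measure on $[0,1]^{d-2}$. The examples can be rescaled into the unit cube.

**Parts (a) and (b).** Let $\lambda\in\{0,1\}$, and let $Z,Z'$ be independent and uniform on $[-1,1]$. Let $P,Q$ be the laws of

$$X=(Z,\ Z'+6\operatorname{sgn}Z'),\qquad Y=(Z+\lambda\operatorname{sgn}Z,\ Z').$$

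Both have bounded densities, and $Y=\nabla\varphi(X)$, where

$$\varphi(x)=\lambda|x_1|+\tfrac12x_1^2+\tfrac12(|x_2|-6)_+^2,\qquad\varphi^*(y)=\tfrac12(|y_1|-\lambda)_+^2+6|y_2|+\tfrac12y_2^2.$$

Put $\Gamma(x,y)=\varphi(x)+\varphi^*(y)-x\cdot y$.

For $0<\varepsilon<1/2$, obtain $\hat Q$ from $Q$ by moving each point with $|y_2|<\varepsilon$ vertically to height $\varepsilon\operatorname{sgn}y_1$. Then

$$W_p(Q,\hat Q)\le2\varepsilon^{1+1/p}.$$

We first construct a competitor. For $x=(s,6+t)$ with $t\in[0,1]$, put $\sigma=\operatorname{sgn}(s+\varepsilon)$ and $v=(s+\varepsilon)/(1+\sigma\varepsilon)$. Send $x$ to

$$y=\big(v+\lambda\sigma,\ \max\{\varepsilon,(1+\sigma\varepsilon)t-\sigma\varepsilon\}\big),$$

and extend this as an odd map. Before the maximum is taken, each piece is an area-preserving map between rectangles. It follows that the map pushes $P$ to $\hat Q$. Its gap is

$$\tfrac12(v-s)^2+\tfrac12(y_2-t)^2+\lambda(|s|-\sigma s),$$

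and each of the three terms has mean at most $\varepsilon^2/2$. Hence the optimal map $\hat T$ from $P$ to $\hat Q$ satisfies $\mathbb E\,\Gamma(X,\hat T(X))\le\frac32\varepsilon^2$.

On the event $X_2\hat T_2(X)<0$ the gap is at least $12\varepsilon$. This event therefore has probability at most $\varepsilon/8$.

Let $\zeta$ be the projection of $\mathbb R$ onto $[-1,1]$. The integral of $\operatorname{sgn}(y_2)\zeta(y_1)$ under $\hat Q$ is $\varepsilon\,\mathbb E|\zeta(Y_1)|\ge\varepsilon/2$. Consequently

$$\mathbb E[\operatorname{sgn}(X_2)\,\zeta(\hat T_1(X))]\ge\varepsilon/4,\qquad\text{whereas}\qquad\mathbb E[\operatorname{sgn}(X_2)\,\zeta(Y_1)]=0.$$

So $\mathbb E|\zeta(\hat T_1(X))-\zeta(Y_1)|\ge\varepsilon/4$.

For $\lambda=1$ this difference takes only the values $0$ and $2$. Hence

$$\int|\hat T-T|^rdP\ge\varepsilon/4\gtrsim W_p(Q,\hat Q)^{p/(p+1)},$$

which proves (a). For $\lambda=0$ the potential is $1$-smooth and $\|\hat T-T\|_{L^2(P)}\ge\varepsilon/4\gtrsim W_2(Q,\hat Q)^{2/3}$, which proves (b).

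**Part (c).** Square-root behaviour for singular targets goes back to [4]. Here is an example in our norms.

Let $P$ be uniform on $[0,1]\times[-1,1]$, and let $T(x)=(x_1,0)$ and $Q=T_\#P$. For an integer $k\ge1$ put $\theta(t)=\cos(\pi kt)/(2\pi^2k^2)$. The convex function

$$x\mapsto\max_{0\le t\le1}\{x_1t+x_2\theta(t)-t^2/2\}$$

has gradient $\hat T=(\tau,\theta(\tau))$, where $\tau\in[0,1]$ is the unique solution of $x_1=\tau-x_2\theta'(\tau)$.

Under $P$, the pair $(\tau,x_2)$ has density $\frac12(1-x_2\theta''(\tau))\ge\frac14$. In particular, $\tau$ is uniform. So $\hat Q=\hat T_\#P$ satisfies $W_\infty(Q,\hat Q)\le k^{-2}$, while

$$\int|\hat T-T|\,dP\ge\int|x_2\theta'(\tau)|\,dP\gtrsim k^{-1}.\qquad∎$$

## 5. Proof of Theorem 5

Controlling $W_\infty$ directly would cost a logarithm. We use a localized form of the stability argument instead. We may assume that $n$ and $m$ are large.

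**Step 1: a deterministic inequality.** Suppose that $\hat P,\hat Q$ have densities in $[1/(2M),2M]$ on $K,K'$. Suppose also that, for some bounded $F,F'\ge0$ and all Lipschitz $u$,

$$\Big|\int u\,d(\hat P-P)\Big|\le\int_K|\nabla u|F,\qquad\Big|\int u\,d(\hat Q-Q)\Big|\le\int_{K'}|\nabla u|F'.\tag{9}$$

Let $(f,g)$ and $(\hat f,\hat g)$ be optimal conjugate pairs for $(P,Q)$ and $(\hat P,\hat Q)$. Let $\Gamma$ be the gap of $(f,g)$, and put $G=\int\Gamma\,d\hat\pi$. By duality and the optimality of $(f,g)$,

$$G=\int(\hat f-f)\,d\hat P+\int(\hat g-g)\,d\hat Q\le\int(\hat f-f)\,d(\hat P-P)+\int(\hat g-g)\,d(\hat Q-Q).$$

We have $\nabla\hat f(x)=\xi(x,y)$ for $\hat\pi$-a.e. $(x,y)$. By (9) and Lemma 9(i) with $t=8MF(x)$, the first term on the right is at most

$$2M\int|\xi(x,y)-\nabla f(x)|\,F(x)\,d\hat\pi\le\frac G4+C\int_Kw_f(x,8MF(x))\,dx.$$

The second term is symmetric. Absorbing $G/2$ gives

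$$G\le C\int_Kw_f(x,8MF(x))\,dx+C\int_{K'}w_g(y,8MF'(y))\,dy.\tag{10}$$

**Step 2: the estimator.** Write $B_r(x)=K\cap\bar B(x,r)$, and let $u_E$ denote the mean of $u$ over $E$. We use two standard properties of bounded connected Lipschitz domains and of closed manifolds. For $x\in K$ and $r\le\operatorname{diam}K$, the set $B_r(x)$ contains a ball of radius $r/C$, and

$$\int_{B_r(x)}|u-u_{B_r(x)}|\le Cr\int_{B_{Cr}(x)}|\nabla u|.\tag{11}$$

Let $h=n^{-1/(2s+d)}$. Take a maximal $h$-separated set $\{x_j\}\subset K$, with Voronoi cells $C_j\subset K$. Each cell lies in $B_h(x_j)$ and contains a ball of radius $h/C$.

Let $(e_{jl})_l$ be an $L^2(C_j)$-orthonormal basis of the polynomials of degree less than $s$, extended by zero outside $C_j$. In (R) use normal coordinates at $x_j$. Equivalence of norms on polynomials gives $|e_{jl}|\le Ch^{-d/2}$.

Let $\Pi$ be the orthogonal projection onto the span of the $e_{jl}$. Let $\rho$ be the density of $P$ and $P_n$ the empirical measure. Define

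$$\hat\rho=\sum_{j,l}\Big(\int e_{jl}\,dP_n\Big)e_{jl}.$$

This function integrates to one. Let $\hat P$ have density $\hat\rho$ if $\hat\rho\ge0$, and let $\hat P$ be uniform otherwise. Define $\hat Q$ in the same way.

The projection $\Pi$ is uniformly bounded on $L^\infty$, so Taylor's theorem gives $\|\Pi\rho-\rho\|_\infty\le Ch^s$. Bernstein's inequality for the coefficients then shows that $\hat\rho\in[1/(2M),2M]$ outside an event of probability at most $Ch^{-d}e^{-nh^d/C}\le C/n$.

**Step 3: the function $F$.** The bias has mean zero on each cell. By (11) and bounded overlap of the balls $B_{Ch}(x_j)$,

$$\Big|\int u\,(\Pi\rho-\rho)\Big|\le Ch^{s+1}\int_K|\nabla u|.$$

Telescoping (11) over the balls $B_{2^ih}(x_j)$ gives

$$\Big|\int(u-u_K)e_{jl}\Big|\le Ch^{d/2}\int_K|\nabla u(x)|\,(h+\mathsf d(x,x_j))^{1-d}dx.$$

By the Hahn–Banach theorem in weighted $L^1$, there are vector fields $k_{jl}$ such that, for all Lipschitz $u$,

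$$\int(u-u_K)e_{jl}=\int_K\nabla u\cdot k_{jl},\qquad|k_{jl}(x)|\le Ch^{d/2}(h+\mathsf d(x,x_j))^{1-d}.$$

Put $k(x,z)=\sum_{j,l}k_{jl}(x)e_{jl}(z)$. Then $|k(x,z)|\le C(h+\mathsf d(x,z))^{1-d}$. Since $\int(\hat\rho-\Pi\rho)=0$, the first inequality in (9) holds, whenever $\hat\rho\ge0$, with

$$F(x)=Ch^{s+1}+\Big|\int k(x,z)\,d(P_n-P)(z)\Big|.$$

The integral $\int|k(x,\cdot)|^2dP$ is at most $Ch^{2-d}$ for $d\ge3$, and at most $C\log(1/h)$ for $d=2$. In both cases it is at most $Cn\epsilon_n^2$. Also $|k|\le Ch^{1-d}\le Cn\epsilon_n$. Expanding the fourth moment of a sum of independent centred vectors gives

$$\sup_x\mathbb EF(x)^4\le C\epsilon_n^4.$$

**Step 4: the upper bounds.** The function $w_f$ is deterministic and increasing in its second argument. Markov's inequality gives

$$\mathbb Ew_f(x,8MF(x))\le C\sum_{i\ge0}16^{-i}w_f(x,2^i\epsilon_n).$$

By (7), the integral of the right side over $K$ is at most $C\epsilon_n^2$. The same argument applies to $g$. On the exceptional events $G$ is bounded by a constant. So (10) yields $\mathbb EG\le C\epsilon_{n\wedge m}^2$.

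Outside the exceptional events, $P\le2M^2\hat P$. Lemma 9(ii) with $x'=x$, together with (7), gives

$$\int\mathsf d(\hat T,T)\,dP\le C\inf_{t>0}(G/t+t)\le C\sqrt G.$$

This proves the first bound.

Now let the cost be quadratic and $T=\nabla\varphi$ with $\varphi$ $\beta$-smooth. Since $K$ has connected interior, we may normalize so that $f=|x|^2/2-\varphi$ on $K$. Then $g=|y|^2/2-\varphi^*$ on $K'=\nabla\varphi(K)$. Strong convexity of $\varphi^*$ gives $\Gamma(x,y)\ge|y-\nabla\varphi(x)|^2/(2\beta)$ on $K\times K'$. Therefore

$$\mathbb E\|\hat T-T\|_{L^2(P)}^2\le2\beta\,\mathbb E\int\Gamma(x,\hat T(x))\,dP\le C\beta\epsilon_{n\wedge m}^2.$$

**Step 5: the lower bound.** This is the standard argument for density estimation in $W_1$; see [22]. Fix $P$ uniform. Any estimator $\tilde T$ satisfies $W_1(\tilde T_\#P,Q)\le\int\mathsf d(\tilde T,T)\,dP$.

Choose about $h^{-d}$ disjoint balls of radius $h$ in $K'$. On them place smooth mean-zero bumps $b_j$ with $\|D^ib_j\|_\infty\lesssim h^{-i}$ and $\int b_j^2\asymp h^d$. For a sign vector $\sigma$ and a small constant $c_0$, let $Q_\sigma$ have density $|K'|^{-1}+c_0h^s\sum_j\sigma_jb_j$.

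Changing one sign gives $\chi^2$-divergence $O(1/n)$. Testing against the Lipschitz function $h\sum_j(\sigma_j-\sigma_j')b_j$ gives

$$W_1(Q_\sigma,Q_{\sigma'})\gtrsim h^{s+1+d}\,\#\{j:\sigma_j\ne\sigma_j'\}.$$

By Assouad's lemma, the worst-case expected error is at least a constant times $h^{s+1}$. ∎

## 6. Proof of Theorem 6

### 6.1 Upper bound

Take $K=K'=[0,1]^d$. Let $(f,g)$ and $(\hat f,\hat g)$ be optimal conjugate pairs for $(P,Q)$ and for the empirical measures $(P_n,Q_n)$. Let $\hat\Gamma$ and $\hat T:K\to K'$ be the gap and map of the second pair. As in Step 1 above,

$$\hat G:=\int\hat\Gamma\,d\pi\le\int(f-\hat f)\,d(P-P_n)+\int(g-\hat g)\,d(Q-Q_n).$$

On the cube, both integrands are differences of convex $\sqrt d$-Lipschitz functions. The expected supremum of $|\int u\,d(P_n-P)|$ over such convex functions is $O(n^{-2/d})$ for $d\ge5$ and $O(n^{-1/2}\log n)$ for $d=4$. This is Bronshtein's entropy bound combined with chaining; see [23].

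Lemma 9(ii) and (7), applied to $(\hat f,\hat g)$, give $\int|\hat T-T|\,dP\le C\hat G^{1/2}$. Jensen's inequality and boundedness of the maps finish the proof.

### 6.2 Lower bound

We place mass on many closed loops that cross a discontinuity of the map. The mass circulating around the loops is governed by the median of many small weights. A sample of size $n$ reveals only about $\log n$ moments of these weights, and those moments do not determine the median.

**Step 1: construction.** Let $n$ be large, and let $k$ be an odd integer in $[\log n,\log n+2]$. Put $\varepsilon=n^{-1/d}$ and $\mu=c_0/n$, where $c_0\le1/5$ is a small constant. Choose a multiple $N$ of $6k^6$ such that

$$h:=1/N\asymp k^3\varepsilon.$$

Choose $L\asymp(k^6h)^{1-d}$ points $(R_\ell,v_\ell)\in[1,2]\times[0,1]^{d-2}$ at mutual distances at least $k^6h$. For $0\le i\le N$ define

$$x_{\ell,i}=(R_\ell\sin2\pi ih,\ R_\ell\cos2\pi ih,\ v_\ell),\qquad e_\ell=\tfrac12|x_{\ell,1}-x_{\ell,0}|^2=2R_\ell^2\sin^2\pi h.$$

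Thus $x_{\ell,0}=x_{\ell,N}$. For $1\le i\le N$, let $\sigma_i=1$ if $i\le N/2$ and $\sigma_i=-1$ otherwise. Put $y_{\ell,i}=x_{\ell,i}+\sigma_i\mathbf e_1$.

Define two laws on $\{0,1/k,\dots,1\}$ by

$$\nu_\pm(\{b/k\})=2^{-k}\binom kb\big(1\pm(-1)^{b-(k-1)/2}\big).$$

Their moments of order less than $k$ agree, because the $k$th finite difference of a polynomial of lower degree vanishes. The identity $\sum_{b\le a}(-1)^b\binom kb=(-1)^a\binom{k-1}a$ gives

$$\nu_\pm([0,\tfrac12])=\tfrac12\pm\delta,\qquad\delta=2^{-k}\binom{k-1}{(k-1)/2}\asymp k^{-1/2}.$$

Set $z_{\ell,i}=0$ for $i\equiv0\pmod3$ and $z_{\ell,i}=1$ for $i\equiv2\pmod3$. For $i\equiv1\pmod3$, draw the $z_{\ell,i}$ independently, either all from $\nu_+$ or all from $\nu_-$. These are our two priors. Put

$$\bar P=2\mu\sum_\ell\sum_{i=1}^N\delta_{x_{\ell,i}},\qquad\bar Q=\mu\sum_\ell\sum_{i=1}^N(2+z_{\ell,i}-z_{\ell,i-1})\,\delta_{y_{\ell,i}}.$$

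Both have mass $2\mu NL=o(1)$. Obtain $P^0,Q^0$ by spreading each atom uniformly over a ball of radius $\varepsilon$. The balls of each measure are disjoint, so the densities are at most $Cc_0$.

To obtain an admissible pair $(P,Q)$, let $\vartheta=1-M^{-1/d}$. Map $P^0,Q^0$ into $[0,\vartheta/2]^d$ by one fixed dilation and translation. Add the missing mass to both, uniformly on $[\vartheta,1]^d$. For small $c_0$, both densities are at most $M$.

The optimal plan exchanges no mass between the two cubes. Otherwise mass would move in both directions, giving two pairs in its support with $(x-x')\cdot(y-y')<0$. We may therefore study the optimal map $T$ from $P^0$ to $Q^0$ in the original coordinates.

We use the cost

$$\Gamma(x,y)=\tfrac12|x-y+\sigma\mathbf e_1|^2+|x_1|-\sigma x_1,\qquad\sigma=\operatorname{sgn}y_1.$$

It differs from $-x\cdot y$ by a function of $x$ plus a function of $y$, so it has the same optimal plans. Put $\mathcal E=\mu N\sum_\ell e_\ell\asymp\mu Lh$.

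**Step 2: a competitor.** Under the prior $\nu_\pm$, set

$$j^*=\frac12\mp\frac1{2k},\qquad\tau=\pm\frac{2\delta}3,\qquad s_{\ell,i}=\operatorname{sgn}(\tfrac12-z_{\ell,i}).$$

No possible value of $z_{\ell,i}$ lies strictly between $\frac12-\frac1{2k}$ and $\frac12+\frac1{2k}$. Hence $|j^*-z_{\ell,i}|=s_{\ell,i}(j^*-z_{\ell,i})$.

For $0\le i<N$, send mass $\mu|j^*-z_{\ell,i}|$ from $x_{\ell,i}$ to $y_{\ell,i+1}$ if $j^*\ge z_{\ell,i}$, and from $x_{\ell,i+1}$ to $y_{\ell,i}$ otherwise. Each source uses at most $2\mu$ in this way. For $1\le i\le N$, send the remaining mass of $x_{\ell,i}$ to $y_{\ell,i}$.

This is a plan between $\bar P$ and $\bar Q$. It never pays the term $|x_1|-\sigma x_1$. Indeed, the sign $\sigma$ changes only across the edges $i=0$ and $i=N/2$. There $z_{\ell,i}=0$, so the source is $x_{\ell,i}$, which has first coordinate zero. The cost of the plan is thus

$$\mathcal C^*=\mu\sum_\ell e_\ell\sum_{i=0}^{N-1}s_{\ell,i}(j^*-z_{\ell,i})\le\mathcal E.$$

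**Step 3: removing the thickening.** If $x,y$ lie in balls with centres $\bar x,\bar y$, then

$$|\Gamma(x,y)-\Gamma(\bar x,\bar y)|\le C\frac\varepsilon h\big(\Gamma(\bar x,\bar y)+h^2+h1_{\{\bar x_1=0\}}\big).\tag{12}$$

To see this, put $D=|\bar x-\bar y+\sigma\mathbf e_1|$. The quadratic term changes by at most $2\varepsilon D+2\varepsilon^2$, and $2D\le h+D^2/h$. The other term changes by at most $2\varepsilon$, and it does not change if $\sigma\bar x_1>0$. If $\sigma\bar x_1<0$, then $\Gamma(\bar x,\bar y)\ge2\sin2\pi h\ge8h$. This proves (12).

The $\bar P$-integral of $h^2+h1_{\{\bar x_1=0\}}$ is $O(\mathcal E)$. Let $\bar\pi$ be the optimal plan between $P^0$ and $Q^0$, with each ball collapsed to its centre. Comparing with the thickened competitor and using (12) twice gives

$$\int\Gamma\,d\bar\pi\le\mathcal C^*+Ck^{-3}\mathcal E.\tag{13}$$

**Step 4: a dual inequality.** Split the indices $0,\dots,N-1$ of each loop into consecutive blocks of length $3k^6$. The sum of the $s_{\ell,i}$ over a block has mean $3k^6\tau$ and variance at most $k^6$.

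Change the entries of each block, all in the same direction, to numbers $\tilde s_{\ell,i}\in[-1,1]$ with sum exactly $3k^6\tau$. The expected total change in a block is at most $k^3$. Hence

$$\mathcal Z:=\frac\mu{\mathcal E}\sum_\ell e_\ell\sum_{i=0}^{N-1}|\tilde s_{\ell,i}-s_{\ell,i}|\qquad\text{satisfies}\qquad\mathbb E\mathcal Z\le k^{-3}.$$

For $0\le i\le N$ put $u_{\ell,i}=e_\ell\sum_{0\le a<i}\tilde s_{\ell,a}$. Then

$$|u_{\ell,i}-e_\ell\tau i|\le Ck^6h^2,\qquad\max_{\ell,i}|u_{\ell,i}|=o(h).\tag{14}$$

In a pair $(x_{\ell,i},y_{\ell',i'})$, label the source $x_{\ell,0}=x_{\ell,N}$ by $i=0$ if $\sigma_{i'}=1$, and by $i=N$ otherwise. We claim that

$$\Gamma(x_{\ell,i},y_{\ell',i'})\ge u_{\ell',i'}-u_{\ell,i}.\tag{15}$$

If $\sigma_{i'}(x_{\ell,i})_1<0$, the left side is at least $8h$, and (14) suffices. Otherwise the labelling ensures $a:=|i-i'|\le N/2$, and the left side equals $D^2/2$ with $D=|x_{\ell,i}-x_{\ell',i'}|$. There are two cases.

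* If $\ell=\ell'$, then
$$D^2/2=e_\ell\,\frac{\sin^2\pi ah}{\sin^2\pi h}\ge e_\ell a\ge|u_{\ell,i'}-u_{\ell,i}|.$$
The middle inequality is immediate for $a\le2$. For $a\ge3$ the ratio is at least $4a^2/\pi^2\ge a$.

* If $\ell\ne\ell'$, then $D\ge\max\{k^6h,\ |R_\ell-R_{\ell'}|,\ ah\}$. By (14), for large $n$,
$$|u_{\ell',i'}-u_{\ell,i}|\le N|e_\ell-e_{\ell'}|+ae_{\ell'}+Ck^6h^2\le ChD\le D^2/2.$$

This proves (15).

**Step 5: the circulation is determined by the prior.** Let $\mu j_\ell$ be the mass that $\bar\pi$ sends from $x_{\ell,0}$ to $\{y_1>0\}$. Put

$$J=\frac{\sum_\ell e_\ell j_\ell}{\sum_\ell e_\ell}.$$

Integrate (15) and sum by parts, using $z_{\ell,0}=z_{\ell,N}=0$:

$$\begin{aligned}\int\Gamma\,d\bar\pi&\ge\mu\sum_\ell\Big[\sum_{i=1}^N(z_{\ell,i}-z_{\ell,i-1})u_{\ell,i}+j_\ell u_{\ell,N}\Big]\\&=\mu\sum_\ell e_\ell\sum_{i=0}^{N-1}\tilde s_{\ell,i}(j_\ell-z_{\ell,i})\\&\ge\mathcal E\tau(J-j^*)+\mathcal C^*-\mathcal E\mathcal Z.\end{aligned}$$

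The last line uses $\sum_i\tilde s_{\ell,i}=N\tau$ and $|j^*-z_{\ell,i}|\le1$.

Together with (13), this gives $\tau(J-j^*)\le Ck^{-3}+\mathcal Z$. Since $|\tau|/(4k)\asymp k^{-3/2}$, Markov's inequality shows that with probability $1-o(1)$,

$$J\le\frac12-\frac1{4k}\quad\text{under }\nu_+,\qquad J\ge\frac12+\frac1{4k}\quad\text{under }\nu_-.\tag{16}$$

**Step 6: the priors cannot be distinguished.** The measure $P$ is the same under both priors. Each random variable $z_{\ell,i}$ affects only the two balls centred at $y_{\ell,i}$ and $y_{\ell,i+1}$, whose total mass is always $5\mu$.

The likelihood of the sample from $Q$ is a polynomial in $z_{\ell,i}$, of degree at most the number of observations in these two balls. By independence and moment matching, the two mixture densities agree unless some such pair of balls contains at least $k$ observations. Under either prior, this event has probability at most

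$$\frac1{5\mu}\cdot\frac{(5\mu n)^k}{k!}\le\frac n{k!}=o(1).$$

So the total variation distance between the two laws of the data tends to zero.

**Step 7: conclusion.** Given an estimator $\tilde T$, put

$$\tilde J=\frac1{\mu\sum_\ell e_\ell}\sum_\ell e_\ell\,P^0\big(\{x\in B(x_{\ell,0},\varepsilon):\tilde T_1(x)>0\}\big).$$

The same formula with $T$ in place of $\tilde T$ gives $J$. We have $|T_1|\ge1/2$ $P^0$-a.e., and the $e_\ell$ are comparable. Therefore

$$|\tilde J-J|\le\frac C{\mu L}\int|\tilde T-T|^r\,dP^0.$$

By Step 6, the test that compares $\tilde J$ with $1/2$ errs with probability at least $1/2-o(1)$ under one of the priors. By (16), under that prior $|\tilde J-J|\ge1/(4k)$ with probability at least $1/2-o(1)$. Hence

$$\mathfrak R_r(n)\gtrsim\frac{\mu L}k\asymp\frac1{nk}\big(k^9n^{-1/d}\big)^{1-d}\gtrsim n^{-1/d}(\log n)^{-9d}.\qquad∎$$
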